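\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reff}{R_{\mathrm{eff}}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\tbl}{t_{\mathrm{bl}}}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\taubl}{\tau_{\mathrm{bl}}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{\bf Cover times and blanket times by integration by parts}
\author{Claude}
\date{Autonomous unpublished manuscript}
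\maketitle

\begin{abstract}
Ding, Lee, and Peres proved that the cover time and the blanket times of
a finite network are all of order $\cC M^2$, where $\cC$ is the total
conductance and $M$ is the expected maximum of the Gaussian free field.
We give a short proof. Each direction comes from one explicit potential
function, whose drift along the walk is computed by Gaussian integration
by parts.

The lower bound on the cover time, previously the hard direction, takes
less than a page. It uses no local times, isomorphism theorem, metric
graph, chaining, or concentration inequality. It gives
$\tcov\ge\frac12\cC M^2$ for every network, and the constant $\frac12$
is optimal.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Run a simple random walk on a finite connected graph $G=(V,E)$ with at
least two vertices, and denote by $\taucov$ the number of steps it needs
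to see all of $V$. With $\E_v$ standing for expectation when the walk
starts at $v$, the {\em cover time} is
\[
\tcov(G)=\max_{v\in V}\E_v\taucov .
\]
The {\em Gaussian free field} (GFF) on $G$ is a centered Gaussian vector
$\{\eta_x\}_{x\in V}$ for which $\E(\eta_x-\eta_y)^2$ is the effective
resistance $\reff(x,y)$. Its expected maximum,
\[
M=\E\max_{x\in V}\eta_x ,
\]
is determined by these resistances. Ding, Lee, and Peres \cite{DLP}
discovered that $\tcov(G)$ and $|E|M^2$ agree up to universal constants.
The purpose of this paper is to give a simpler proof of their theorem.

\medskip\noindent{\bf The blanket time.}
Let $\pi$ be the stationary distribution, and let $N_x(k)$ count the
visits to $x$ at times $0,1,\dots,k$. For $0<\delta<1$, put
\begin{equation}\label{eq:blanket}
\taubl(\delta)=\min\Big\{k\ge1:\ \min_x\frac{N_x(k)}{\pi(x)}\ \ge\
\delta\max_x\frac{N_x(k)}{\pi(x)}\Big\}.
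\end{equation}
The {\em strong $\delta$-blanket time} is
$\tbl(G,\delta)=\max_v\E_v\taubl(\delta)$. Winkler and Zuckerman
\cite{WZ} conjectured that blanket times exceed the cover time by at
most a factor depending on $\delta$, and this too was proved in
\cite{DLP}. For graphs, our argument gives both results in the following
form.

\begin{theorem}\label{thm:graphs}
There is a universal constant $C$ such that for every $G$ as above and
every $0<\delta<1$,
\[
|E|\,M^2\ \le\ \tcov(G)\ \le\ \tbl(G,\delta)\ \le\
\frac{C}{(1-\delta)^2}\,|E|\,M^2 .
\]
\end{theorem}

\noindent{\bf Majorizing measures.}
The main theorem of \cite{DLP}, which is Theorem~\ref{thm:main} below,
covers all finite reversible chains and is phrased through Talagrand's
functional
\[
\gamma_2(I,d)=\inf\ \max_{x\in I}\ \sum_{k\ge0}2^{k/2}
\operatorname{diam}(\mathcal A_k(x)).
\]
Here $(I,d)$ is a finite metric space, the infimum runs over
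successively finer partitions $\mathcal A_0,\mathcal A_1,\dots$ of $I$
with $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$, and
$\mathcal A_k(x)$ is the cell containing $x$. We write $A\asymp B$ when
$A/B$ lies between two positive universal constants, and
$A\asymp_\delta B$ when the constants may depend on $\delta$.

\medskip\noindent{\bf Theorem (MM)}
(Fernique, Talagrand; see \cite{T87} and \cite[Thm.~2.1.1]{T05}).
{\em If $\{\eta_x\}_{x\in I}$ is a centered Gaussian vector and
$d(x,y)^2=\E(\eta_x-\eta_y)^2$, then
$\E\max_x\eta_x\asymp\gamma_2(I,d)$.}

\medskip
We use this theorem once, in the last line of the proof, to rewrite $M$
as $\gamma_2(V,\sqrt{\reff})$. No estimate on the random walk depends on
it, and in particular Theorem~\ref{thm:graphs} does not.

\subsection{Related work}

Matthews \cite{Matthews} estimated the cover time by hitting times, to
within a factor $O(\log|V|)$. Kahn, Kim, Lov\'asz, and Vu \cite{KKLV}
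reduced the gap to $O((\log\log|V|)^2)$, for blanket times as well. The
proof in \cite{DLP} starts from the generalized second Ray--Knight
theorem \cite{EKMRS}, an identity in law between local times and squares
of the GFF. The upper bound then follows from Gaussian concentration,
with an additional argument in discrete time. The lower bound is much
harder: a well-separated tree is extracted from the majorizing measures
theory, and a second moment argument is run along it. Lehec \cite{Lehec}
reproved the upper bound on the cover time by chaining, but his lower
bound is in terms of the smaller functional $\gamma_1$.

The simplest earlier proof of the full lower bound that we know is
Zhai's \cite{Zhai}; see also Zeitouni's notes \cite{Zeitouni}. Ding
\cite{Ding} had reduced a sharp form of the bound to a stochastic
domination of local times by the GFF, which he proved for trees. Lupu
\cite{Lupu} and Zhai obtained the domination in general. This route
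carries the Ray--Knight theorem over to the metric graph (or to finer
and finer subdivisions of $G$), and uses the first Ray--Knight theorem
to see that the set of positive local time is connected. It finishes
with concentration estimates for the maximum of the field and for the
inverse local time. A discrete version of Lupu's coupling, related to
the FK--Ising model, appears in \cite{LST}. Our lower bound replaces all
of these steps by Lemma~\ref{lem:Phi}. We have not seen the potential
function of that lemma elsewhere, although its one-point case is
Tetali's formula for hitting times \cite{Tetali}; see
Remark~\ref{rem:tetali}.

Our upper bound is closer to earlier work. The use of Gaussian
integration by parts to connect fields with walks goes back to Brydges,
Fr\"ohlich, and Spencer \cite{BFS}. Sabot and Tarr\`es \cite{ST} and
Bauerschmidt, Helmuth, and Swan \cite{BHS} derived isomorphism theorems
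from the generator of the walk taken together with its local times. Our
potential \eqref{eq:Psi} has the form that occurs in Eisenbaum's
isomorphism theorem \cite{Eisenbaum}, and the calculation in
Lemma~\ref{lem:Psi} is a variant of the one in \cite[Lem.~2.1]{BHS}.
What we add is to apply it to the oscillation of the local times and to
stop at the blanket time itself. This removes the need for tail
estimates, and discrete time then follows from Jensen's inequality.

\subsection{Preliminaries}

{\bf Networks.}
A {\em network} $G$ consists of a finite set $V$ with $|V|\ge2$ and
conductances $c_{xy}=c_{yx}\ge0$ whose support is a connected graph.
Loops are allowed. Put
\[
c_x=\sum_y c_{xy},\qquad \cC=\sum_x c_x,\qquad
p_{xy}=\frac{c_{xy}}{c_x},\qquad \pi(x)=\frac{c_x}{\cC}.
\]
The random walk $X_0,X_1,\dots$ has transition probabilities $p_{xy}$,
and $\tcov$ and $\tbl$ are defined as before. A graph has unit
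conductances and $\cC=2|E|$.

Let $e_x$ denote the standard basis vectors of $\R^V$, let $\one$ be the
all-ones vector, and let $\langle\cdot,\cdot\rangle$ be the standard
inner product. The Laplacian
\[
(\Delta f)_x=\sum_y c_{xy}(f_x-f_y)
\]
is symmetric and positive semidefinite, and its kernel is spanned by
$\one$. By definition, $\reff(x,y)=g_x-g_y$ for any $g$ with
$\Delta g=e_x-e_y$.

\medskip\noindent{\bf Continuous time and local times.}
Let $\xi_0,\xi_1,\dots$ be i.i.d.\ exponential variables of mean one,
independent of the walk. Set $J_k=\xi_0+\dots+\xi_{k-1}$, and let
$Y_t=X_k$ for $J_k\le t<J_{k+1}$. Stopping times in continuous time
refer to the filtration that reveals, at time $t$, the pairs $(J_k,X_k)$
with $J_k\le t$. The vector $L_t\in\R^V$ of {\em local times} is given
by
\[
L_t^x=\frac1{c_x}\int_0^t\one_{\{Y_s=x\}}\,ds .
\]
The continuous-time strong blanket time is
$\tbl^\star(G,\delta)=\max_v\E_v\taubl^\star(\delta)$, where
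\[
\taubl^\star(\delta)=\inf\big\{t>0:\ \min_xL_t^x\ge\delta\max_xL_t^x\big\}.
\]
Neither blanket condition can hold while some vertex is unvisited. Thus
$\taubl(\delta)\ge\taucov$ and $\taubl^\star(\delta)\ge J_{\taucov}$.
Since $\E_vJ_{\taucov}=\E_v\taucov$, we get
\begin{equation}\label{eq:trivial}
\tcov(G)\le\min\{\tbl(G,\delta),\ \tbl^\star(G,\delta)\}.
\end{equation}

While $Y_t=x$, the coordinate $L_t^x$ grows at speed $1/c_x$ and the
walk jumps to $y$ at rate $p_{xy}$. So the Markov process $(L_t,Y_t)$
has generator
\begin{equation}\label{eq:generator}
\cG\Psi(\ell,x)=\frac1{c_x}\Big(\frac{\partial\Psi}{\partial\ell_x}(\ell,x)
-\sum_yc_{xy}\big(\Psi(\ell,x)-\Psi(\ell,y)\big)\Big).
\end{equation}
Dynkin's formula says that if $\Psi:\R^V\times V\to\R$ is continuously
differentiable in $\ell$ and $S$ is a bounded stopping time, then
\begin{equation}\label{eq:dynkin}
\E_v\Psi(L_S,Y_S)=\Psi(0,v)+\E_v\int_0^S\cG\Psi(L_t,Y_t)\,dt .
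\end{equation}

\medskip\noindent{\bf Gaussian moments.}
The upper bound uses the standard equivalence of Gaussian moments
\cite[Cor.~3.2]{LT}: there is a universal $K_0$ such that every centered
Gaussian vector $Z$ in a finite-dimensional normed space satisfies
\begin{equation}\label{eq:moments}
\E\|Z\|^3\le K_0\,(\E\|Z\|)^3 .
\end{equation}

\subsection{Outline}

Here is the full statement to be proved.

\begin{theorem}[Ding, Lee, and Peres {\cite[Thm.~1.9]{DLP}}]\label{thm:main}
Every network $G$ satisfies, for all $0<\delta<1$,
\[
\tcov(G)\ \asymp\ \cC\,\big[\gamma_2(V,\sqrt{\reff})\big]^2\
\asymp_\delta\ \tbl(G,\delta)\ \asymp_\delta\ \tbl^\star(G,\delta).
\]
\end{theorem}

We never couple the walk with the field. The field serves only to build
deterministic functions of the form $x\mapsto\E[F(\eta)\,\eta_x]$. The
Laplacian of such a function is $\E[F(\eta)(\Delta\eta)_x]$, and
integration by parts turns this into a derivative of $F$
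(Section~\ref{sec:gff}).

In Section~\ref{sec:blanket} we choose $F$ so as to track the gap
between the largest and smallest local times. On average, the gap is at
most a small fraction of the mean local time plus $O(M^2)$. Until the
blanket time it is at least a fixed fraction, so the blanket time is
$O(\cC M^2)$.

In Section~\ref{sec:cover} we take $F$ to be the maximum of the field
over the unvisited vertices. This leads to a potential whose initial
mean is at least $M^2$, which loses at most $2/\cC$ per step on average,
and which vanishes at the cover time.

\section{Gaussian processes and local times}

\subsection{The Gaussian free field}\label{sec:gff}

We normalize the field to have $\pi$-average zero. Let
\[
\cH=\Big\{f\in\R^V:\ \sum_x\pi(x)f_x=0\Big\},
\]
and let $\eta$ be the centered Gaussian vector whose density on $\cH$ is
proportional to $\exp(-\frac12\langle f,\Delta f\rangle)$. For any
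vertex $v_0$, the map $f\mapsto f-f_{v_0}\one$ is a linear bijection
from $\cH$ to $\{f:f_{v_0}=0\}$ that preserves
$\langle f,\Delta f\rangle$. Hence $\eta-\eta_{v_0}\one$ is the pinned
field used in \cite{DLP}, and the two fields have the same expected
maximum $M>0$. The symbol $\E$ without a subscript will always average
over $\eta$.

For $x\in V$, define
\[
u^x=e_x-\pi(x)\one\ \in\cH .
\]

\begin{lemma}[Integration by parts]\label{lem:ibp}
If $F:\cH\to\R$ is continuous and grows at most polynomially, then for
every $x\in V$,
\[
\E\big[F(\eta)\,(\Delta\eta)_x\big]
=\frac{d}{ds}\Big|_{s=0}\E\,F(\eta+su^x).
\]
\end{lemma}

\begin{proof}
Translating the variable of integration in $\cH$ gives
\[
\E\,F(\eta+su^x)=\E\Big[F(\eta)\exp\Big(s\langle u^x,\Delta\eta\rangle
-\tfrac{s^2}{2}\langle u^x,\Delta u^x\rangle\Big)\Big].
\]
Differentiate at $s=0$, and note that
$\langle u^x,\Delta\eta\rangle=(\Delta\eta)_x$ because $\Delta\one=0$.
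\end{proof}

The lemma recovers the familiar formula for the increments.

\begin{cor}\label{cor:reff}
For all $x,y\in V$, we have $\E(\eta_x-\eta_y)^2=\reff(x,y)$.
\end{cor}

\begin{proof}
If $\Delta g=e_x-e_y$, then $\eta_x-\eta_y=\sum_zg_z(\Delta\eta)_z$.
Lemma~\ref{lem:ibp} with $F(f)=f_x-f_y$ now gives
$\E(\eta_x-\eta_y)^2=\sum_zg_z(u^z_x-u^z_y)=g_x-g_y$.
\end{proof}

\subsection{The blanket time}\label{sec:blanket}

\begin{theorem}\label{thm:blanket}
There is a universal constant $C$ such that for every network $G$ and
every $0<\delta<1$,
\[
\max\{\tbl(G,\delta),\ \tbl^\star(G,\delta)\}\le
\frac{C}{(1-\delta)^2}\,\cC M^2 .
\]
\end{theorem}

For $f\in\R^V$, write $\osc(f)=\max_xf_x-\min_xf_x$. This is a seminorm
on $\R^V$ and a norm on $\cH$. By symmetry of the field,
$\E\osc(\eta)=2M$. Given $h>0$, put $\varphi=\eta+h\one$ and define
\begin{equation}\label{eq:Psi}
\Psi(\ell,x)=\E\big[\varphi_x\,\osc\big(\ell+\tfrac12\varphi^2\big)\big],
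\qquad \ell\in\R^V,\ x\in V,
\end{equation}
where the square is taken coordinatewise.

\begin{lemma}\label{lem:Psi}
The function $\Psi$ is continuously differentiable in $\ell$, and
$\cG\Psi\le2M/\cC$ everywhere.
\end{lemma}

\begin{proof}
Fix $\ell$. For $y\ne z$, the difference between coordinates $y$ and $z$
of $\ell+\frac12\varphi^2$ is a polynomial in $\eta\in\cH$ with nonzero
linear part $h(\eta_y-\eta_z)$. So the coordinates are almost surely
distinct. Let $a$ and $b$ be the random vertices at which the largest
and the smallest occur. In a neighborhood of $\ell+\frac12\varphi^2$ we
then have $\osc(f)=f_a-f_b$.

Since $\osc$ is Lipschitz, the difference quotients below are bounded by
polynomials in $\eta$, and we may differentiate under the expectation.
First,
\[
\frac{\partial\Psi}{\partial\ell_y}(\ell,x)
=\E\big[\varphi_x(\one_{\{a=y\}}-\one_{\{b=y\}})\big],
\]
which is continuous in $\ell$ by dominated convergence. Second, by
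Lemma~\ref{lem:ibp},
\begin{align*}
\sum_yc_{xy}\big(\Psi(\ell,x)-\Psi(\ell,y)\big)
&=\E\big[(\Delta\eta)_x\,\osc\big(\ell+\tfrac12\varphi^2\big)\big]
=\E\big[\varphi_au^x_a-\varphi_bu^x_b\big]\\
&=\E\big[\varphi_x(\one_{\{a=x\}}-\one_{\{b=x\}})\big]
-\pi(x)\,\E[\eta_a-\eta_b].
\end{align*}
Substituting both into \eqref{eq:generator} leaves
$\cG\Psi(\ell,x)=\E[\eta_a-\eta_b]/\cC\le\E\osc(\eta)/\cC=2M/\cC$.
\end{proof}

\begin{prop}\label{prop:osc}
There is a universal constant $K$ such that for all $v\in V$, all
$0<\eps\le1$, and every stopping time $S$ with $\E_vS<\infty$,
\[
\E_v\osc(L_S)\le\eps\,\frac{\E_vS}{\cC}+\frac{KM^2}{\eps}.
\]
\end{prop}

\begin{proof}
By Fatou's lemma we may assume that $S$ is bounded. Take
$h=2M/\eps\ge2M$, and write $\omega=\osc(\eta)$. As $\eta$ has
$\pi$-average zero, $|\varphi_x|\le h+\omega$ for all $x$, and therefore
$\osc(\frac12\varphi^2)\le(h+\omega)\omega$. Using $\E\varphi_x=h$, the
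triangle inequality for $\osc$, and \eqref{eq:moments}, we obtain for
all $\ell$ and $x$
\[
|\Psi(\ell,x)-h\osc(\ell)|\le\E\big[(h+\omega)^2\omega\big]
\le2h^2\,\E\omega+2\,\E\omega^3\le4(1+K_0)h^2M .
\]
Apply this at both ends of \eqref{eq:dynkin}. Together with
Lemma~\ref{lem:Psi}, it gives
\[
h\,\E_v\osc(L_S)\le\frac{2M}{\cC}\,\E_vS+8(1+K_0)h^2M .
\]
Dividing by $h$ proves the claim with $K=16(1+K_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blanket}]
Fix $v\in V$ and an integer $n\ge1$. By Proposition~\ref{prop:osc} with
$\eps=(1-\delta)/2$, every stopping time $S$ of finite mean obeys the
implication
\begin{equation}\label{eq:criterion}
\E_v\osc(L_S)\ge\frac{1-\delta}{\cC}\,\E_vS
\quad\Longrightarrow\quad
\E_vS\le\frac{4K}{(1-\delta)^2}\,\cC M^2 .
\end{equation}
Call $\ell\in[0,\infty)^V$ {\em unbalanced} if
$\min_x\ell_x\le\delta\max_x\ell_x$. Such a vector satisfies
\begin{equation}\label{eq:unbalanced}
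\osc(\ell)\ge(1-\delta)\max_x\ell_x\ge\frac{1-\delta}{\cC}\sum_xc_x\ell_x .
\end{equation}

In continuous time, take $S=\min\{\taubl^\star(\delta),n\}$. The vector
$L_t$ is unbalanced for $t<S$, and by continuity also for $t=S$. Since
$\sum_xc_xL_S^x=S$, the hypothesis of \eqref{eq:criterion} follows from
\eqref{eq:unbalanced}.

In discrete time, let $\sigma=\min\{\taubl(\delta),n\}$ and take the
stopping time $S=J_\sigma$. The holding times are independent of
$X=(X_k)_{k\ge0}$, and $\sigma$ is a function of $X$. Hence
$\E_vS=\E_v\sigma$, and the vector $\ell=\E_v[L_S\mid X]$ has
coordinates $\ell_x=N_x(\sigma-1)/c_x$. This vector is unbalanced: by
\eqref{eq:blanket} if $\sigma\ge2$, and because it has a zero coordinate
if $\sigma=1$. Also $\sum_xc_x\ell_x=\sigma$. As $\osc$ is convex,
Jensen's inequality and \eqref{eq:unbalanced} give
\[
\E_v\osc(L_S)\ge\E_v\osc(\ell)\ge\frac{1-\delta}{\cC}\,\E_v\sigma
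=\frac{1-\delta}{\cC}\,\E_vS .
\]

So the conclusion of \eqref{eq:criterion} holds in both cases. Letting
$n\to\infty$ proves the theorem with $C=4K$.
\end{proof}

\section{The cover time}\label{sec:cover}

The lower bound concerns the discrete-time walk. From the previous
section it needs only Lemma~\ref{lem:ibp}.

\begin{theorem}\label{thm:cover}
Every network $G$ satisfies
\[
\tcov(G)\ \ge\ \sum_v\pi(v)\,\E_v\taucov\ \ge\
\frac{\cC}{2}\,\E\Big[\big(\max_x\eta_x\big)^2\Big]\ \ge\ \frac{\cC}{2}\,M^2 .
\]
\end{theorem}

\subsection{A potential for the unvisited set}

For $A\subseteq V$, let $m_A=\max_{y\in A}\eta_y$, with the convention
$m_\emptyset=0$. For $x\in V$, define
\begin{equation}\label{eq:Phi}
\Phi(A,x)=\E\big[(m_A-\eta_x)^2-\eta_x^2\big]=\E\big[m_A^2-2m_A\eta_x\big].
\end{equation}
In particular, $\Phi(\emptyset,x)=0$. We think of $x$ as the position of
the walk and of $A$ as the set it has yet to visit.

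\begin{lemma}\label{lem:Phi}
Let $A\subseteq V$ and $x\in V$.
\begin{enumerate}
\item[(i)] We have $\Phi(A\setminus\{x\},x)\ge\Phi(A,x)$.
\item[(ii)] If $A\ne\emptyset$ and $x\notin A$, then
$\sum_yp_{xy}\Phi(A,y)=\Phi(A,x)-2/\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every value of $\eta$, either $m_A=\eta_x$ or
$m_A=m_{A\setminus\{x\}}$. In both cases
$(m_A-\eta_x)^2\le(m_{A\setminus\{x\}}-\eta_x)^2$, so (i) follows from
the first expression in \eqref{eq:Phi}.

In the setting of (ii), adding $su^x$ to $\eta$ subtracts $s\pi(x)$ from
every coordinate in $A$, and hence from $m_A$. Lemma~\ref{lem:ibp}
therefore gives $\E[m_A(\Delta\eta)_x]=-\pi(x)$. By the second
expression in \eqref{eq:Phi},
\[
\sum_yp_{xy}\big(\Phi(A,y)-\Phi(A,x)\big)
=\frac{2}{c_x}\,\E\big[m_A(\Delta\eta)_x\big]=-\frac{2}{\cC}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Start the walk at $v$, and let $A_k=V\setminus\{X_0,\dots,X_k\}$. On the
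event $\{k<\taucov\}$, the set $A_k$ is nonempty and does not contain
$X_k$. On this event, parts (i) and (ii) of Lemma~\ref{lem:Phi} give in
turn
\[
\E_v\big[\Phi(A_{k+1},X_{k+1})\mid X_0,\dots,X_k\big]
\ \ge\ \sum_yp_{X_ky}\,\Phi(A_k,y)\ =\ \Phi(A_k,X_k)-\frac2{\cC}.
\]
Thus $\Phi(A_k,X_k)+2k/\cC$, stopped at $\taucov$, is a submartingale.
The function $\Phi$ takes finitely many values, $\taucov$ has finite
mean, and $A_{\taucov}=\emptyset$. Optional stopping and one more use of
(i) yield
\[
\frac2{\cC}\,\E_v\taucov\ \ge\ \Phi(V\setminus\{v\},v)\ \ge\ \Phi(V,v)
=\E[m_V^2]-2\,\E[m_V\eta_v].
\]
Now average over $v$ with weights $\pi(v)$. The last term disappears,
because $\sum_v\pi(v)\eta_v=0$. Finally,
$\E[m_V^2]\ge(\E m_V)^2=M^2$.
\end{proof}

\begin{remark}\label{rem:tetali}
For $A=\{y\}$, part (ii) of Lemma~\ref{lem:Phi} says that
$x\mapsto\frac{\cC}{2}\big(\Phi(\{y\},x)-\Phi(\{y\},y)\big)$ solves the
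equations for the mean hitting time of $y$. The mean hitting time from
$x$ is therefore
$\frac{\cC}{2}\big(\reff(x,y)+\E\eta_y^2-\E\eta_x^2\big)$, which is a
form of Tetali's formula \cite{Tetali}. The potential \eqref{eq:Phi}
arises from this case when the value of the field at one target is
replaced by its maximum over all remaining targets.
\end{remark}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorems~\ref{thm:graphs} and~\ref{thm:main}]
Let $T$ be either $\tbl(G,\delta)$ or $\tbl^\star(G,\delta)$. By
Theorem~\ref{thm:cover}, inequality \eqref{eq:trivial}, and
Theorem~\ref{thm:blanket},
\[
\tfrac12\,\cC M^2\ \le\ \tcov(G)\ \le\ T\ \le\ \frac{C}{(1-\delta)^2}\,\cC M^2 .
\]
With $\cC=2|E|$, this gives Theorem~\ref{thm:graphs}. For a general
network it shows that $T\asymp_\delta\cC M^2$, and the choice
$\delta=\frac12$ shows that $\tcov(G)\asymp\cC M^2$. By
Corollary~\ref{cor:reff} and Theorem~(MM), we have
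$M\asymp\gamma_2(V,\sqrt{\reff})$, and Theorem~\ref{thm:main} follows.
\end{proof}

\section{Open problems and further discussion}

The constant $\frac12$ in Theorem~\ref{thm:cover} cannot be increased.
On the complete graph with $n$ vertices, the field has the same
increments as $n$ independent centered Gaussians of variance $1/n$. So
$M^2\sim2(\log n)/n$ and $\frac12\cC M^2\sim n\log n$, which matches the
coupon collector's estimate $\tcov\sim n\log n$. This example was
already noted in \cite{DLP}.

For graphs, Zhai \cite{Zhai} proved that
$\tcov\ge\big(1-C\sqrt{t_{\mathrm{hit}}/\tcov}\,\big)|E|M^2$, where
$t_{\mathrm{hit}}$ is the largest mean hitting time.
Theorem~\ref{thm:cover} removes the error term. His method also gives
exponential concentration of $\taucov$, whereas the argument here
addresses only expectations.

We have not tried to optimize the constant in the opposite direction.

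\begin{question}
What is the least constant $C$ such that $\tcov(G)\le C\,\cC M^2$ for
every network $G$?
\end{question}

\end{document}
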